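# A necessary and sufficient condition for point spectrum on the transition line of the extended Harper's model

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the extended Harper's model with Lyapunov exponent $L>0$, pure point and singular continuous spectrum were each known to occur for dense sets of frequencies on the transition line $\beta(\alpha)=L$. We decide every frequency. The spectrum is pure point for almost every phase if $\sum_n (q_{n+1}/q_n)e^{-Lq_n}$ converges, and purely singular continuous for almost every phase if it diverges. We also give an explicit necessary and sufficient condition for each phase outside a set of Hausdorff dimension zero. In the non-singular case we characterize the frequencies for which all phases have singular continuous spectrum. The results include the almost Mathieu operator.

## 1. Introduction

Let $\alpha$ be irrational, $0\le\lambda_1+\lambda_3<1$, $0<\lambda_2<1$, and
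$$c(y)=\lambda_1e^{-2\pi iy}+\lambda_2+\lambda_3e^{2\pi iy}.$$
The extended Harper's model acts on $\ell^2(\mathbb Z)$ by
$$(H_\theta u)(j)=c\big(\theta+(j+\tfrac12)\alpha\big)u(j+1)+\overline{c\big(\theta+(j-\tfrac12)\alpha\big)}\,u(j-1)+2\cos2\pi(\theta+j\alpha)\,u(j).$$
The case $\lambda_1=\lambda_3=0$ is the supercritical almost Mathieu operator (AMO). By Jitomirskaya and Marx [JM], the Lyapunov exponent on the spectrum is
$$L=\ln\frac\kappa\mu>0,\qquad \kappa=\frac{1+\sqrt{1-4\lambda_1\lambda_3}}2,\qquad \mu=\frac{\lambda_*+\sqrt{\lambda_*^2-4\lambda_1\lambda_3}}2,$$
where $\lambda_*=\max(\lambda_1+\lambda_3,\lambda_2)$. Jensen's formula gives $\ln\mu=\int_0^1\ln|c|$.

Let $p_n/q_n$ be the convergents of $\alpha$, and write $\|y\|=\operatorname{dist}(y,\mathbb Z)$ for real $y$. Let $\mathcal Z$ be the set of real zeros of $c$ modulo 1, counted with multiplicity. There are at most two, and the model is called *non-singular* if there are none. Put
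$$h_n(\theta)=\prod_{z\in\mathcal Z}\big\|q_n(\theta+\tfrac\alpha2-z)\big\|,$$
so that $h_n=1$ in the non-singular case. The usual arithmetic exponents are
$$\beta=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n},\qquad \tilde\beta=\limsup_{n\to\infty}\frac{\ln(q_{n+1}h_n(\theta))}{q_n},\qquad \gamma=\limsup_{|k|\to\infty}\frac{-\ln\|2\theta+k\alpha\|}{|k|}.$$

### Previous results

**Off the transition line.** For the AMO, Avila, You and Zhou [AYZ] proved purely singular continuous spectrum for $L<\beta$, and localization for a.e. $\theta$ for $L>\beta$. Jitomirskaya and Liu [JL] obtained an arithmetic condition on the phase and the exponential asymptotics of the eigenfunctions. Recent results on simultaneous frequency and phase resonances [L1, L2, HW] also concern strict inequalities between exponents.

For the extended model, Han and Jitomirskaya [HJ], extending [JKS], proved pure point spectrum for a.e. $\theta$ if $L>\beta$, and singular continuous spectrum if $L<\tilde\beta$. In the singular case, a conjecture of Han, Jitomirskaya and Yang [HJY] predicts in particular pure point spectrum when $\gamma=0$ and $L>\tilde\beta$.

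**On the transition line $\beta=L$.** Avila, Jitomirskaya and Zhou [AJZ] for the AMO, and Yang [Y] for the extended model, constructed two dense sets of frequencies. For one, the spectrum is pure point for a.e. $\theta$. For the other, it is purely singular continuous for all $\theta$ (in the singular case, for $\theta$ in an explicit full measure set). Both sets come from successive perturbation of the frequency. To my knowledge, no criterion deciding the spectral type of a given frequency on the line was known, even for the AMO.

### New results

Define
$$t_n=\frac{q_{n+1}}{q_n}\,e^{-Lq_n}.$$

**Theorem 1.** *Let $\alpha$ be any irrational number.*

*(a) If $\sum t_n<\infty$, then $H_\theta$ has pure point spectrum for a.e. $\theta$.*

*(b) If $\sum t_n=\infty$, then $H_\theta$ has purely singular continuous spectrum for a.e. $\theta$.*

*(c) If $\sum t_n^2<\infty$, the set of $\theta$ with pure point spectrum has Hausdorff dimension one in every interval.*

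*(d) For every $\theta$ with $\sum t_n^2h_n(\theta)^2=\infty$, the spectrum is purely singular continuous.*

*In particular, in the non-singular case, the spectrum is purely singular continuous for all $\theta$ if and only if $\sum t_n^2=\infty$.*

For example, continue any finite continued fraction so that $q_{n+1}/q_n\sim n^{-s}e^{Lq_n}$. Then $\beta=L$ and $t_n\sim n^{-s}$. In the non-singular case, the ranges $s>1$ and $s\le\frac12$ recover the theorems of [AJZ, Y]. The range $\frac12<s\le1$ gives a third dense class on the line: almost every phase has singular continuous spectrum, while a set of phases of dimension one has pure point spectrum.

In the singular case, given a phase allowed in [Y], one recovers the singular continuous statement there from (d) by choosing $t_n\sim\prod_{z\in\mathcal Z}\|2q_n(\theta-z)\|^{-1}=e^{o(q_n)}$.

We next state the criterion for individual phases. Throughout the paper,
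$$\eta=10^{-4}L.$$
Call $\theta$ *non-resonant* if there is $c_0>0$ such that
$$\|2\theta+k\alpha\|\ge c_0e^{-\eta|k|}\quad\text{for all }k\in\mathbb Z.$$
This includes all phases that are Diophantine with respect to $\alpha$. Apart from countably many, the remaining phases lie in $\limsup_k\{\theta:\|2\theta+k\alpha\|<e^{-\eta|k|}\}$, so they form a set of Hausdorff dimension zero. Put
$$\tau_n=\frac{t_n\,h_n(\theta)}{\|2q_n\theta\|+q_n/q_{n+1}},\qquad \Lambda_n=\{x\in\mathbb Z:\ q_n/3\le|x|<q_{n+1}/3\}.$$

**Theorem 2.** *Let $\alpha$ be any irrational number and let $\theta$ be non-resonant.*

*(a) If $\sum\tau_n^2<\infty$, then $H_\theta$ has pure point spectrum. Otherwise it has purely singular continuous spectrum.*

*(b) There is $C=C(\lambda)$ such that every normalized eigenfunction $u$ satisfies, for all large $n$,*
$$C^{-1}\tau_n-e^{-\eta q_n}\le\|u\|_{\ell^2(\Lambda_n)}\le C\tau_n+e^{-\eta q_n}.$$

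*(c) $H_\theta$ has a basis of exponentially decaying eigenfunctions if and only if $\limsup q_n^{-1}\ln\tau_n<0$. If $\gamma=0$, this is equivalent to $L>\tilde\beta$.*

Part (c) proves the localization half of the conjecture of [HJY] in the case $\gamma=0$, $2\theta\notin\alpha\mathbb Z+\mathbb Z$. For the zero-dimensional set of phases excluded from Theorem 2, we claim only Theorem 1(d).

**Method.** The standard localization and Gordon estimates lose factors $e^{o(q_n)}$, and on the transition line such factors decide the answer. We use instead an exact three-term recurrence for the values of a solution along a suitable arithmetic progression of step $q_n$. By Chambers' formula, this recurrence is very close to a Wannier–Stark ladder
$$(D_0+l)\,r_l=b\,(r_{l-1}+r_{l+1}),\qquad |b|\asymp\tau_n.$$
The uncontrolled subexponential factors cancel from $b$. An eigenfunction expansion with weights built from $(\tau_n)$ then shows that the ladder is centred at $l=0$ for spectrally almost every energy.

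## 2. Preliminaries

### 2.1. Normalization and two standard facts

Conjugate $H_\theta$ by a diagonal unitary and divide by $\kappa$. The eigenvalue equation becomes
$$a_ju(j+1)+a_{j-1}u(j-1)+v(\theta+j\alpha)u(j)=Eu(j),\tag{1}$$
where
$$a(y)=|c(y)|/\kappa,\qquad a_j=a\big(\theta+(j+\tfrac12)\alpha\big),\qquad v(y)=2\kappa^{-1}\cos2\pi y.$$
We never divide by $a_j$, so some $a_j$ may vanish.

Put $\varrho=\lambda_1\lambda_3/\kappa^2$. Then $|\varrho|<1$ and $\kappa^{-1}=1+\varrho$. The function $a^2$ is an even trigonometric polynomial of degree at most two, and its coefficient of $e^{4\pi iy}$ is $\varrho$. Factoring $c$ gives
$$a(y)=e^{-L}\,|1-\zeta_1e^{2\pi iy}|\,|1-\zeta_2e^{2\pi iy}|,\qquad|\zeta_1|,|\zeta_2|\le1.\tag{2}$$
The $\zeta$'s of modulus one are the numbers $e^{-2\pi iz}$, $z\in\mathcal Z$.

**Fact A.** *$H_\theta$ has no absolutely continuous spectrum, for any $\theta$.*

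In the non-singular case, positivity of $L$ gives this for a.e. $\theta$, and the absolutely continuous spectrum of a minimal family does not depend on $\theta$ [LS, R]. In the singular case $\liminf_{j\to\pm\infty}a_j=0$, so the operator is a trace class perturbation of a direct sum of finite matrices.

**Fact B** (eigenfunction expansion [B]). *Let $f\in\ell^2(\mathbb Z)$ be strictly positive. For spectrally almost every $E$, equation (1) has a solution $u\ne0$ with $fu\in\ell^2$.*

Indeed, let $\nu_{xy}$ be the matrix elements of the spectral resolution, $\nu=\sum_x f(x)^2\nu_{xx}$, and $\rho_{xy}=d\nu_{xy}/d\nu$. For $\nu$-a.e. $E$, every column of $\rho$ solves (1), $|\rho_{xy}|^2\le\rho_{xx}\rho_{yy}$, and $\sum_x f(x)^2\rho_{xx}=1$. Take a nonzero column.

A *generalized eigenfunction* will mean a solution $u\neq0$ of (1), with $E$ in the spectrum, such that $|u(x)|\le C(1+|x|)$. Whenever such a $u$ is given, we fix a site $x_*$ with $u(x_*)\ne0$.

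### 2.2. Transfer matrices

Let
$$F(y)=\begin{pmatrix}E-v(y)&-1\\ a(y+\frac\alpha2)^2&0\end{pmatrix},\qquad M_k(y)=F(y+(k-1)\alpha)\cdots F(y),$$
$$A_k(y)=\prod_{j=0}^{k-1}a\big(y+(j+\tfrac12)\alpha\big).$$
Let $P_k(y)$ be the determinant of $E$ minus the operator in (1), with phase $y$, restricted to $[0,k-1]$. Set $P_0=1$ and $P_{-1}=0$. By induction,
$$M_k(y)=\begin{pmatrix}P_k(y)&-P_{k-1}(y+\alpha)\\ wP_{k-1}(y)&-wP_{k-2}(y+\alpha)\end{pmatrix},\qquad w=a\big(y+(k-\tfrac12)\alpha\big)^2.\tag{3}$$

Since $v$ and $a$ are even, so is $P_k(y-\frac{k-1}2\alpha)$. Its coefficient of $e^{2\pi iky}$ is $(-1)^kd_k$, where $d_k=(1+\varrho)d_{k-1}-\varrho d_{k-2}$. Thus
$$P_k\big(y-\tfrac{k-1}2\alpha\big)=\mathcal P_k(2\cos2\pi y),\tag{4}$$
where $\mathcal P_k$ is a polynomial of degree $k$ with leading coefficient $(-1)^kd_k$. The numbers $d_k=1+\varrho+\dots+\varrho^k$ are bounded away from zero.

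The usual transfer matrix of $H_\theta$, multiplied by its denominator $c$, is a continuous cocycle with exponent $L+\ln\mu=\ln\kappa$ on the spectrum. The upper left entry of its $k$-th iterate is $\kappa^kP_k$. Over an irrational rotation, the exponent of a continuous cocycle bounds its growth rate from above uniformly in the phase [Fu]. Hence, for $E$ in the spectrum and every $\epsilon>0$,
$$\sup_y\|M_k(y)\|\le C_\epsilon e^{\epsilon k},\qquad \sup_yA_k(y)\le C_\epsilon e^{(\epsilon-L)k}.\tag{5}$$

For integers $i\le j$, write
$$P(i,j)=P_{j-i-1}(\theta+(i+1)\alpha),\qquad A(i,j)=a_i\cdots a_{j-1}.$$
Cramer's rule on the open interval $(i,j)$ gives, for every solution of (1) and $i\le x\le j$,
$$P(i,j)\,u(x)=A(i,x)P(x,j)\,u(i)+A(x,j)P(i,x)\,u(j).\tag{6}$$

### 2.3. Periodic approximation

At index $n$ we write $q=q_n$, $p=p_n$ and $\delta=q\alpha-p$. Recall that $\frac1{2q_{n+1}}\le|\delta|\le\frac1{q_{n+1}}$, and that $\|k\alpha\|\ge|\delta|$ for $0<|k|<q_{n+1}$.

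We write $f\preceq g$ if $|f|\le e^{o(q)}g$ as $n\to\infty$ along the indices under consideration. The $o(q)$ may depend on $\lambda,\alpha,\theta,E,u$, but is uniform in all other variables. Constants in $\asymp$ depend only on $\lambda$.

Call $n$ a *Liouville index* if $|\delta|\le e^{-40\eta q}$. At other indices $q_{n+1}<e^{40\eta q}$, so
$$\tau_n\le(q_{n+1}/q)^2e^{-Lq}\le e^{-Lq/2}\qquad(n\text{ not Liouville}).\tag{7}$$

If $\theta$ is non-resonant, then every large Liouville index satisfies
$$\|2q\theta\|\ge e^{-\eta q}.\tag{8}$$
To see this, choose $|k|\le q/2$ with $\|2\theta+kp/q\|=\|2q\theta\|/q$. This quantity is at least $c_0e^{-\eta q/2}-|\delta|$.

Let $\tilde F,\tilde M_k,\tilde P_k$ be defined with $p/q$ in place of $\alpha$, at the same $E$. Put $T=\operatorname{tr}\tilde M_q$. This is a real trigonometric polynomial of degree at most $q$, and it is $1/q$-periodic by cyclicity of the trace. By (3) and (4), its coefficient of $e^{2\pi iqy}$ is
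$$(-1)^{q+p(q-1)}(d_q-\varrho d_{q-2})=-(1+\varrho^q).$$
This gives Chambers' formula [C]:
$$T(y)=\text{const}-2(1+\varrho^q)\cos2\pi qy,\qquad|T'(y)|\asymp q\|2qy\|.\tag{9}$$

**Lemma 3.** *Let $E$ be in the spectrum. At Liouville indices the following hold for $0\le k\le2q$.*

*(i) $\|M_k\|_{C^2}\preceq1$ and $\|M_k-\tilde M_k\|_{C^1}\preceq|\delta|$.*

*(ii) Both $A_k$ and its Lipschitz constant are $\preceq e^{-Lk}$.*

*(iii) There is a number $A_*\asymp e^{-Lq}h_n(\theta)$ such that, for all $x\in\mathbb Z$,*
$$A(x,x+q)-A_*\preceq e^{-Lq}(1+|x|/q)|\delta|.$$

*Proof.* By (5), all $M_k$ with $k\le2q$ are bounded by some $B=e^{o(q)}$. Corresponding factors of $M_k$ and $\tilde M_k$ differ by at most $C|\delta|$. Expanding in these differences gives
$$\|M_k-\tilde M_k\|\le B\big((1+CB|\delta|)^{2q}-1\big)\preceq|\delta|.$$
All entries are trigonometric polynomials of degree $O(q)$, so Bernstein's inequality gives (i). Part (ii) follows from (5) by telescoping, since $a$ is Lipschitz.

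Let $A^\circ(y)=\prod_{j=0}^{q-1}a(y+\frac\alpha2+\frac{jp}q)$, which is $1/q$-periodic. The expansion above, applied to $e^La$, gives $A_q-A^\circ\preceq e^{-Lq}|\delta|$. Use this at $y=\theta+xp/q$, together with (ii), and set $A_*=A^\circ(\theta)$. By (2),
$$A_*=e^{-Lq}\prod_{s=1}^2\big|1-\zeta_s^qe^{2\pi iq(\theta+\alpha/2)}\big|\asymp e^{-Lq}h_n(\theta).\qquad\square$$

For a solution of (1), put $U_j=(u(j),\,a_{j-1}u(j-1))^{\mathsf T}$. Then
$$F(\theta+j\alpha)U_j=a_jU_{j+1},\qquad \operatorname{adj}F(\theta+j\alpha)\,U_{j+1}=a_jU_j.$$
With $K(y)=M_q(y)+\operatorname{adj}M_q(y-\delta)$, it follows that
$$A(x,x+q)U_{x+q}+A(x-q,x)U_{x-q}=K(\theta+x\alpha)U_x.\tag{10}$$
At Liouville indices, Lemma 3 gives
$$\|K-T\cdot I\|_{C^1}\preceq|\delta|.\tag{11}$$
If $u$ is a generalized eigenfunction, then (10) at $x=x_*$, together with (9) and (11), yields
$$T(\theta)\preceq|\delta|+e^{-Lq}\preceq e^{-40\eta q}.\tag{12}$$

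## 3. Decay outside the resonant window

This section is a version of Jitomirskaya's interpolation argument [J, JKS]. It treats distances $X$ satisfying
$$q/3\le X<q_{n+1}/3,\qquad X|\delta|\ge e^{-40\eta q}.\tag{13}$$

**Lemma 4.** *Assume (13). As $X\to\infty$, uniformly over real $y$ and nonempty integer intervals $I$ with $|I|\le X$,*
$$\prod_{j\in I}|2\sin\pi(y+j\alpha)|\ge e^{-40\eta|I|-o(X)}\min_{j\in I}\|y+j\alpha\|.$$

*Proof.* Fix $0<r<1$. The function $f_r(y)=\ln\max(|2\sin\pi y|,r)$ is continuous and has nonnegative mean. Hence $\sum_{j\in I}f_r(y+j\alpha)\ge-o(X)$ uniformly. Also,
$$\ln|2\sin\pi y|\ge f_r(y)-\ln^+(r/\|y\|).$$

Split $I$ into $m+1$ blocks of length at most $q$, with $m\le|I|/q$. From each block remove the point $y+j\alpha$ nearest to $\mathbb Z$. Points in one block are $\frac1{2q}$-separated modulo 1. So the remaining points of a block contribute at most $\sum_{i\ge1}\ln^+(4rq/i)\le4rq$ to the sum of the $\ln^+$ terms. Over all blocks this is at most $16rX$.

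The $m+1$ removed points are $|\delta|$-separated. The product of their distances to $\mathbb Z$ is therefore at least $m!\,(|\delta|/2)^m\min_{j\in I}\|y+j\alpha\|$. Since $m!\ge(X/q)^me^{-X/q}$, condition (13) gives
$$m!\,(|\delta|/2)^m\ge e^{-X/q}\Big(\frac{e^{-40\eta q}}{2q}\Big)^m\ge e^{-40\eta|I|-o(X)}.$$
As $r$ is arbitrary, the lemma follows. $\square$

**Lemma 5.** *Let $\theta$ be non-resonant and let $u$ be a generalized eigenfunction. If $X=|x|$ is large and satisfies (13), then $|u(x)|\le e^{-500\eta|x|}$.*

*Proof.* Put $s=\lfloor X/10\rfloor$, $k=4s+1$ and $J=([-s,s]\cup[x-s,x+s])\cap\mathbb Z$. The $k+1$ nodes $\xi_m=2\cos2\pi(\theta+m\alpha)$, $m\in J$, satisfy
$$|\xi_m-\xi_{m'}|=|2\sin\pi(m-m')\alpha|\cdot|2\sin\pi(2\theta+(m+m')\alpha)|.$$
For distinct $m,m'\in J$ we have
$$\|(m-m')\alpha\|\ge|\delta|\ge e^{-120\eta X}/X,\qquad\|2\theta+(m+m')\alpha\|\ge c_0e^{-3\eta X}.$$
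The set $J\setminus\{m\}$ is a union of at most three intervals. By Lemma 4,
$$\prod_{m'\ne m}|\xi_m-\xi_{m'}|\ge e^{-80\eta k-369\eta X-o(X)}=e^{-401\eta X-o(X)}.$$

Lagrange interpolation gives
$$(-1)^kd_k=\sum_{m\in J}\frac{\mathcal P_k(\xi_m)}{\prod_{m'\ne m}(\xi_m-\xi_{m'})}.$$
Hence some $m\in J$ satisfies
$$|P(m-2s-1,m+2s+1)|=|\mathcal P_k(\xi_m)|\ge e^{-402\eta X}.$$
By (5) and (6), every $x'$ with $|x'-m|\le s+|x_*|$ then satisfies
$$|u(x')|\le e^{402\eta X-Ls+o(X)}\le e^{-500\eta X}.$$
If $m\in[-s,s]$, this applies to $x'=x_*$, which is impossible for large $X$. So $|m-x|\le s$, and it applies to $x'=x$. $\square$

## 4. The ladder

The following proposition is the main step. It does not assume that $\theta$ is non-resonant.

**Proposition 6.** *Let $u$ be a generalized eigenfunction, and let $n$ be a large Liouville index satisfying (8). Put*
$$N=\lfloor e^{-20\eta q}/|\delta|\rfloor,\qquad\omega=e^{-10\eta q}.$$
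*There are a unit vector $\varphi\in\ell^2(\mathbb Z)$ supported in $\{|j|<q/3\}$, a number $b$ with $|b|\asymp\tau_n$, and numbers $r_l$ with $|r_l|\le e^{4\eta q}(1+|l|)$, such that for $|l|\le N$,*
$$\Big(\sum_{|j|\le q/2}|u(lq+j)-r_l\varphi(j)|^2\Big)^{1/2}\le\omega\big(|r_{l-1}|+|r_l|+|r_{l+1}|\big)\tag{14}$$
*and*
$$D_l\,r_l=b_l^-r_{l-1}+b_l^+r_{l+1}.\tag{15}$$
*The coefficients in (15) satisfy*
$$|D_l-D_0-l|\le\omega|l|,\qquad|b_l^\pm-b|\le\omega\,(|b|+1+|l|).\tag{16}$$

*Proof.* **Step 1: a large determinant.** Put $y_j=\theta+jp/q$ and $\Pi=\max_j|\tilde P_{q-1}(y_j)|$. We claim that
$$\Pi\ge e^{-3\eta q}.\tag{17}$$
Let $w_j$ and $w_j'$ be the values of $a^2$ and $(a^2)'$ at $y_j+\frac p{2q}$. Since $a^2=|c|^2/\kappa^2$, we have $|w_j'|^2\le Cw_j$. Differentiating the trace and using (3),
$$T'(\theta)=\sum_{j=0}^{q-1}\operatorname{tr}\big(\tilde F'(y_j)\tilde M_{q-1}(y_{j+1})\big)=-\sum_{j=0}^{q-1}\Big(v'(y_j)\tilde P_{q-1}(y_{j+1})+w_j'\tilde P_{q-2}(y_{j+2})\Big).$$

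The matrix $\tilde M_q(y_{j+1})$ has trace $T(\theta)$ and off-diagonal entries $O(\Pi)$. By (2), its determinant lies in $[0,16e^{-2Lq}]$. Its lower right entry $m_j=-w_j\tilde P_{q-2}(y_{j+2})$ therefore satisfies
$$m_j^2\le|T(\theta)||m_j|+16e^{-2Lq}+C\Pi^2.$$
By (12), $m_j\preceq\Pi+e^{-40\eta q}$. Moreover,
$$|w_j'\tilde P_{q-2}(y_{j+2})|^2\le C|m_j|\,|\tilde P_{q-2}(y_{j+2})|\preceq|m_j|.$$
Using (8) and (9), we obtain
$$e^{-\eta q}\preceq\Pi+(\Pi+e^{-40\eta q})^{1/2},$$
which proves (17).

**Step 2: the recurrence.** Choose $|j_0|\le q/2$ so that $R=\tilde P_{q-1}(y_{j_0+1})$ has modulus $\Pi$. Put $x_l=j_0+lq$. Translation by $lq$ changes the phase by $l\delta$. So Lemma 3(i) gives
$$P(x_l,x_{l+1})/R-1\preceq e^{-17\eta q}\qquad(|l|\le N+2).\tag{18}$$

Next, $P(x_{l-1},x_{l+1})=S(\theta+l\delta)$, where $S(y)=P_{2q-1}(y+(j_0-q+1)\alpha)$. By Cayley–Hamilton,
$$\tilde M_{2q}=\tilde M_q^2=T\tilde M_q-(\det\tilde M_q)I.$$
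Comparing upper right entries gives
$$\tilde S(y):=\tilde P_{2q-1}\big(y+(j_0+1)\tfrac pq\big)=T(y)\,\tilde P_{q-1}\big(y+(j_0+1)\tfrac pq\big).$$
By Lemma 3(i), $\|S-\tilde S\|_{C^1}\preceq|\delta|$ and $S''\preceq1$. Together with (12), this shows that
$$S'(y)-T'(\theta)R\preceq e^{-20\eta q}\qquad\text{for }|y-\theta|\le e^{-20\eta q}.\tag{19}$$

Apply (6) to the sites $x_{l-1},x_l,x_{l+1}$ and divide by $\delta T'(\theta)R$. The sequence $u(x_l)$ then satisfies (15) with
$$D_l=\frac{S(\theta+l\delta)}{\delta T'(\theta)R},\qquad b_l^-=\frac{A(x_{l-1},x_l)P(x_l,x_{l+1})}{\delta T'(\theta)R},\qquad b_l^+=\frac{A(x_l,x_{l+1})P(x_{l-1},x_l)}{\delta T'(\theta)R}.$$
Since $|T'(\theta)R|\ge e^{-4\eta q}$, integrating (19) gives the first bound in (16).

Set
$$b=\frac{A_*}{\delta\,T'(\theta)}.$$
The second bound in (16) follows from (18), (8) and Lemma 3(iii). Since $q/q_{n+1}\le2q|\delta|=o(\|2q\theta\|)$, we also have
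$$|b|\asymp\frac{e^{-Lq}\,h_n(\theta)\,q_{n+1}}{q\,\|2q\theta\|}\asymp\tau_n.$$

**Step 3: the profile.** For $0\le i\le q$, define
$$g_l(i)=\frac{A(x_l,x_l+i)P(x_l+i,x_{l+1})}{P(x_l,x_{l+1})},\qquad g_l(-i)=\frac{A(x_l-i,x_l)P(x_{l-1},x_l-i)}{P(x_{l-1},x_l)}.$$
Then $g_l(0)=1$, and (6) reads
$$u(x_l\pm i)=g_l(\pm i)\,u(x_l)+g_{l\pm1}(\mp(q-i))\,u(x_{l\pm1}).\tag{20}$$
By Lemma 3, (17) and (18), for $|i|\le q$ and $|l|\le N+1$,
$$g_l(i)\preceq e^{3\eta q-L|i|},\qquad g_l(i)-g_0(i)\preceq e^{6\eta q}|l\delta|\preceq e^{-14\eta q}.\tag{21}$$
Applying (20) at the site $x_*$ gives
$$|u(x_*)|\preceq e^{3\eta q}\big(e^{-L|x_*-j_0|}+e^{-2Lq/5}\big).$$
Hence $|j_0|\le q/10$ for large $n$.

Let $G^2=\sum_{|j|<q/3}g_0(j-j_0)^2$, so that $1\le G\preceq e^{3\eta q}$. Set
$$r_l=G\,u(x_l),\qquad\varphi(j)=g_0(j-j_0)/G\quad(|j|<q/3).$$
Then $r_l$ satisfies (15) and the stated growth bound.

For $|j|\le q/2$, expand $u(lq+j)=u(x_l+j-j_0)$ by (20). The neighbouring base point $x_{l\pm1}$ is at distance at least $2q/5$. If $|j|\ge q/3$, then also $|j-j_0|\ge q/5$. So (21) and $G\ge1$ give
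$$u(lq+j)-r_l\varphi(j)\preceq e^{-14\eta q}\big(|r_{l-1}|+|r_l|+|r_{l+1}|\big).$$
This implies (14). $\square$

By the growth bound on $r_l$, a special case of (14) is
$$\|u(lq+\cdot)-r_l\varphi\|_{\ell^2(|j|\le q/2)}=O(e^{-6\eta q})\qquad(|l|\le2).\tag{22}$$

## 5. Proof of Theorem 2

**Lemma 7** (lower bound). *Let $\theta$ be arbitrary and let $u$ be a normalized eigenfunction. At all large Liouville indices satisfying (8),*
$$\tau_n\le C\|u\|_{\ell^2(\Lambda_n)}+Ce^{-6\eta q}.$$

*Proof.* Since $\|u\|_{\ell^2}=1$, (22) shows that $|r_0|\to1$ and $r_{-1},r_1,r_2\to0$. Equation (15) at $l=0$ gives $D_0=o(|b|+1)$. Hence $|D_1|\le2+o(|b|)$. At $l=1$ it gives
$$|b_1^-||r_0|\le|D_1||r_1|+|b_1^+||r_2|.$$
By (16), it follows that $(1-o(1))|b|\le2|r_1|+O(\omega)$.

The integers in $[q/2,3q/2]$ belong to $\Lambda_n$. So (22) gives $|r_1|\le\|u\|_{\ell^2(\Lambda_n)}+O(e^{-6\eta q})$. $\square$

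**Lemma 8** (upper bound). *Let $\theta$ be non-resonant and suppose $\tau_n\to0$. Let $u$ be a generalized eigenfunction such that*
$$\tau_n\,u(x_*\pm q_n)\to0.\tag{23}$$
*Put $B_n=\|u\|_{\ell^2(|x|<q_n/3)}$ and $\vartheta_n=C_1(\tau_n+e^{-10\eta q_n})$, for a suitable $C_1=C_1(\lambda)\ge1$. Then, for all large $n$,*
$$\|u\|_{\ell^2(\Lambda_n)}\le C\vartheta_nB_n+e^{-100\eta q_n},\tag{24}$$
$$|u(x)|\le C\vartheta_n^{|x|/(2q_n)}B_n+e^{-500\eta|x|}\qquad(x\in\Lambda_n).\tag{25}$$

*Proof.* Lemma 5 handles all $x\in\Lambda_n$ with $|x||\delta|\ge e^{-40\eta q}$. If $n$ is not Liouville, this is all of $\Lambda_n$. So let $n$ be Liouville. By (8), Proposition 6 applies.

Multiply (15) at $l=0$ by $\varphi(x_*)$ and use (22):
$$D_0\big(u(x_*)+o(1)\big)=\sum_\pm b_0^\pm\big(u(x_*\pm q)+o(1)\big).$$
We have $|b_0^\pm|\le C(\tau_n+\omega)$, and $u$ grows at most linearly. So (23) implies $D_0\to0$.

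Consequently $|D_l|\ge|l|/2$ for $1\le|l|\le N$. Writing $\vartheta=\vartheta_n$, we get from (15) and (16) that
$$|r_l|\le\tfrac\vartheta2\big(|r_{l-1}|+|r_{l+1}|\big)\qquad(1\le|l|\le N).$$
For large $n$ we have $\vartheta<\frac12$. The sequences $\vartheta^{l}$ and $\vartheta^{-l}$ satisfy the reverse inequality, so the maximum principle gives
$$|r_l|\le\vartheta^{|l|}|r_0|+\vartheta^{N+1-|l|}e^{4\eta q}(N+2).$$
Now $N\ge e^{20\eta q}-1$, and $|r_0|\ge|u(x_*)|/2$ by (22). Therefore
$$|r_l|\le2\vartheta^{|l|}|r_0|\qquad(|l|\le N/3).$$

Insert this into (14) and use $\omega\le\vartheta$. The case $l=0$ gives $|r_0|\le2B_n$, and bounds the norm of $u$ on $q/3\le|x|\le q/2$ by $C\vartheta B_n$. For $1\le|l|\le N/4$, the norm of $u$ on $|x-lq|\le q/2$ is at most $C\vartheta^{|l|}B_n$.

These sets cover every $x\in\Lambda_n$ with $|x||\delta|<e^{-40\eta q}$. Both estimates follow. $\square$

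**Proof of Theorem 2(a).** Suppose $H_\theta$ has an eigenfunction. The sets $\Lambda_n$ are disjoint, so Lemma 7, (7) and (8) give $\sum\tau_n^2<\infty$. By Fact A, divergence of this series therefore implies purely singular continuous spectrum.

Conversely, suppose $\sum\tau_n^2<\infty$. Apply Fact B with
$$f(x)^2=\frac1{1+x^2}+\sum_n\sum_\pm\frac{\tau_n^2}{1+(x\mp q_n)^2},$$
which is summable in $x$. For spectrally almost every $E$ we obtain a solution $u\ne0$ with $fu\in\ell^2$. The first term of $f^2$ shows that $u$ is a generalized eigenfunction. The second shows that $\sum_n\tau_n^2|u(x_*\pm q_n)|^2<\infty$, so (23) holds.

By (24), for all large $n$,
$$B_{n+1}^2=B_n^2+\|u\|^2_{\ell^2(\Lambda_n)}\le(1+C\vartheta_n^2)B_n^2+2e^{-200\eta q_n}.$$
Since $\sum\vartheta_n^2<\infty$, the sequence $B_n$ is bounded. Thus $u\in\ell^2$. Spectrally almost every $E$ is therefore an eigenvalue, and the spectrum is pure point.

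**Proof of (b).** If there is a normalized eigenfunction $u$, then $\tau_n\to0$ by (a). Also (23) holds and $B_n\le1$. The two bounds follow from (24), Lemma 7 and (7).

**Proof of (c).** If some eigenfunction decays exponentially, the lower bound in (b) gives $\limsup q_n^{-1}\ln\tau_n<0$. Conversely, this inequality gives pure point spectrum by (a), and exponential decay by (25).

For the last assertion, note that $\limsup q_n^{-1}\ln(t_nh_n)=\tilde\beta-L$ and that $t_nh_n\le2\tau_n$. If $\gamma=0$, the proof of (8) gives $\|2q\theta\|\ge e^{-o(q)}$ at Liouville indices, so $\tau_n\preceq t_nh_n$ there. The other indices are covered by (7). $\square$

## 6. Arbitrary phases: proof of Theorem 1(d)

We show that the existence of an eigenfunction forces (8) at all indices that matter. The argument is a second-order form of Gordon's Cayley–Hamilton argument. A different second-order argument, for completely resonant phases, appears in [L2].

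**Lemma 9.** *Let $\theta$ be arbitrary and suppose $H_\theta$ has an eigenfunction $u$. Then every sufficiently large $n$ with $t_nh_n(\theta)\ge e^{-\eta q_n/4}$ is a Liouville index satisfying (8).*

*Proof.* Such an index has $q_{n+1}\ge e^{(L-\eta/4)q}$, so it is Liouville. Since $A_*\asymp t_nh_n\,q/q_{n+1}$, we also have
$$|\delta|/A_*\preceq e^{\eta q/4}.$$

Suppose that $\|2q\theta\|<e^{-\eta q}$ for infinitely many of these indices, and work along them. Put
$$y_*=\theta+x_*\alpha,\qquad W_l=U_{x_*+lq},\qquad Y=K(y_*)/A_*,\qquad(\mathcal LW)_l=W_{l+1}+W_{l-1}.$$
Here $W_0\ne0$ is fixed, while $W_l\to0$ for each $l\ne0$.

By (9) and (11), $\|K'(y)\|\preceq e^{-\eta q}$ for $|y-y_*|\le3|\delta|$. By Lemma 3(iii), $A(x,x+q)/A_*=1+O(e^{-Lq/2})$ for $|x|\le5q$. Dividing (10) by $A_*$ therefore gives
$$\|(\mathcal LW)_l-YW_l\|\preceq e^{-3\eta q/4}\qquad(|l|\le3).\tag{26}$$

By (11), $Y$ differs from a scalar matrix by a matrix of norm $\preceq e^{\eta q/4}$. By (26) at $l=0$, the scalar obeys the same bound. Thus $\|Y\|\preceq e^{\eta q/4}$.

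The matrix $Y$ does not depend on $l$, so it commutes with $\mathcal L$. Applying $\mathcal L-\operatorname{adj}Y$ to the sequence in (26), we obtain
$$\big\|\big((\mathcal L^2-(\operatorname{tr}Y)\mathcal L+\det Y)W\big)_l\big\|\preceq e^{-\eta q/2}\qquad(|l|\le2).$$
This has the form $\sum_{|i|\le2}\chi_iW_{l+i}=o(1)$, with scalars $\chi_i$ independent of $l$ and $\chi_{\pm2}=1$. Choose $i_0$ maximizing $|\chi_i|$, take $l=-i_0$, and divide by $\chi_{i_0}$. Then
$$\|W_0\|\le\sum_{0<|l|\le4}\|W_l\|+o(1)\to0,$$
a contradiction. $\square$

Now suppose $H_\theta$ has an eigenfunction. The indices with $t_nh_n<e^{-\eta q_n/4}$ contribute a finite amount to $\sum t_n^2h_n^2$. At all other large indices, Lemma 9 allows us to apply Lemma 7. Since $t_nh_n\le2\tau_n$, their contribution is finite too. Together with Fact A, this proves Theorem 1(d). $\square$

## 7. Proof of Theorem 1(a)–(c)

Almost every phase is non-resonant. By Theorem 2, it remains to study the convergence of $\sum\tau_n^2$.

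**(a)** We have
$$\int_0^1\min(1,\tau_n^2)\,d\theta\le\int_0^1\min\big(1,t_n^2\|2q_n\theta\|^{-2}\big)\,d\theta\le4t_n.$$
So $\sum t_n<\infty$ implies $\sum\tau_n^2<\infty$ for a.e. $\theta$.

For the remaining parts, let $\mathcal N=\{n:\ t_n\ge e^{-Lq_n/4}\}$. For $n\in\mathcal N$,
$$q_n/q_{n+1}\le e^{-3Lq_n/4}\le t_n.\tag{27}$$

**(b)** If $\sum t_n=\infty$, then $\sum_{n\in\mathcal N}t_n=\infty$. Since $|c|$ is even, its real zeros lie in $\{z,-z\}$ for some $z$. Choose $s_n\in\{0,\frac12\}$ with $\|s_n+p_n/2\pm q_nz\|\ge\frac14$. This is possible because the two signs give the same value. For large $n\in\mathcal N$, set
$$\Omega_n=\big\{\theta:\ \|q_n\theta-s_n\|\le\min(t_n,\tfrac1{100})\big\}.$$
On $\Omega_n$, each factor of $h_n$ is at least $\frac15$. By (27), the denominator of $\tau_n$ is at most $3t_n$ there. Hence $\tau_n\ge\frac1{75}$ on $\Omega_n$.

Clearly $\sum|\Omega_n|=\infty$. The set $\Omega_m$ consists of $q_m$ arcs, and $\Omega_n$ is $1/q_n$-periodic. So for $m<n$ in $\mathcal N$,
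$$|\Omega_m\cap\Omega_n|\le\big(|\Omega_m|+q_m/q_n\big)|\Omega_n|\le\big(|\Omega_m|+e^{-3Lq_m/4}\big)|\Omega_n|.$$
The second moment form of the Borel–Cantelli lemma now gives
$$|\limsup\Omega_n|\ge\limsup_{k\to\infty}\frac{\big(\sum_{n\le k}|\Omega_n|\big)^2}{\sum_{m,n\le k}|\Omega_m\cap\Omega_n|}=1.$$
Thus $\sum\tau_n^2=\infty$ for a.e. $\theta$.

**(c)** For non-resonant $\theta$, (7) and (8) show that $\sum_{n\notin\mathcal N}\tau_n^2<\infty$. If $\sum t_n^2<\infty$, the spectrum is therefore pure point for every non-resonant $\theta$ such that
$$\|2q_n\theta\|\ge\tfrac14\quad\text{for all large }n\in\mathcal N.\tag{28}$$
The phases that fail to be non-resonant have dimension zero. So it suffices to show that (28) defines a set of dimension one in every interval. We may assume that $\mathcal N$ is infinite.

Given an interval, list the sufficiently large $q_n$, $n\in\mathcal N$, as $Q_0<Q_1<\cdots$. The set $\{\theta:\|2Q_k\theta\|\ge\frac14\}$ consists of intervals of length $\epsilon_k=1/(4Q_k)$, separated by gaps of the same length. The given interval contains one of level $0$. Each interval of level $k-1$ contains at least $m_k=Q_k/(4Q_{k-1})$ intervals of level $k$.

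By the standard estimate for such Cantor sets [Fa, Example 4.6], the intersection has dimension at least
$$\liminf_{k\to\infty}\frac{\ln(m_1\cdots m_{k-1})}{-\ln(m_k\epsilon_k)}=\liminf_{k\to\infty}\frac{\ln Q_{k-1}-O(k)}{\ln(16Q_{k-1})}=1,$$
where the last equality follows from (27). This completes the proof of Theorem 1. $\square$

## References

[AJZ] A. Avila, S. Jitomirskaya, Q. Zhou, *Second phase transition line*, Math. Ann. 370 (2018), 271–285.

[AYZ] A. Avila, J. You, Q. Zhou, *Sharp phase transitions for the almost Mathieu operator*, Duke Math. J. 166 (2017), 2697–2718.

[B] Ju. M. Berezanskii, *Expansions in Eigenfunctions of Selfadjoint Operators*, Amer. Math. Soc., 1968.

[C] W. G. Chambers, *Linear-network model for magnetic breakdown in two dimensions*, Phys. Rev. 140 (1965), A135–A143.

[Fa] K. Falconer, *Fractal Geometry*, 2nd ed., Wiley, 2003.

[Fu] A. Furman, *On the multiplicative ergodic theorem for uniquely ergodic systems*, Ann. Inst. H. Poincaré Probab. Statist. 33 (1997), 797–815.

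[HJ] R. Han, S. Jitomirskaya, *Full measure reducibility and localization for Jacobi operators: a topological criterion*, Adv. Math. 319 (2017); arXiv:1608.01032.

[HJY] R. Han, S. Jitomirskaya, F. Yang, *Anti-resonances and sharp analysis of Maryland localization for all parameters*, arXiv:2205.04021.

[HW] J. He, X. Wang, *The sharp spectral transition for almost Mathieu operators via alternating resonances*, arXiv:2608.26590.

[J] S. Jitomirskaya, *Metal-insulator transition for the almost Mathieu operator*, Ann. of Math. 150 (1999), 1159–1175.

[JKS] S. Jitomirskaya, D. Koslover, M. Schulteis, *Localization for a family of one-dimensional quasiperiodic operators of magnetic origin*, Ann. Henri Poincaré 6 (2005), 103–124.

[JL] S. Jitomirskaya, W. Liu, *Universal hierarchical structure of quasiperiodic eigenfunctions*, Ann. of Math. 187 (2018), 721–776.

[JM] S. Jitomirskaya, C. Marx, *Analytic quasi-periodic cocycles with singularities and the Lyapunov exponent of extended Harper's model*, Comm. Math. Phys. 316 (2012), 237–267; erratum, 317 (2013).

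[L1] W. Liu, *Small denominators and large numerators of quasiperiodic Schrödinger operators*, Peking Math. J. 8 (2025), 503–532.

[L2] W. Liu, *A doubled Gordon threshold for palindromic quasiperiodic Schrödinger operators*, arXiv:2607.24188.

[LS] Y. Last, B. Simon, *Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schrödinger operators*, Invent. Math. 135 (1999), 329–367.

[R] C. Remling, *The absolutely continuous spectrum of Jacobi matrices*, Ann. of Math. 174 (2011), 125–171.

[Y] F. Yang, *Spectral transition line for the extended Harper's model in the positive Lyapunov exponent regime*, arXiv:1708.03085.
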